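\documentclass[letterpaper, 12pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\s}{\sigma}
\newcommand{\U}{\Upsilon}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\covol}{\mathrm{covol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Exact Eigenvalues of Random Graph Lifts and the Rank of Polynomials in Random Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

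\begin{abstract}
Let $G$ be a connected graph. The $\phi=\beta$ conjecture on word maps was proposed as a route towards Friedman's conjecture on the new eigenvalues of random lifts of $G$. Both conjectures are now theorems. Neither decides whether a prescribed number inside the spectrum of the universal cover is an eigenvalue of a random lift. For random regular graphs and the number $0$ this is the singularity problem, which was solved by Huang and by M\'esz\'aros.

In this paper we settle the question for every base graph and every number. More generally, we evaluate an arbitrary square matrix over the complex group algebra of a free group at independent random permutations. Outside an event of vanishing probability, the result can be singular on the new functions for only three reasons: it is always singular, it is forced to be singular by the cycles of a single word, or a parity condition fails. For adjacency matrices the third reason can be dropped, and for regular base graphs of degree at least $3$ none of them occurs.

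We also show that over any field, a matrix evaluated at random permutations of $n$ points has rank within $O(\log n)$ of $n$ times its inner rank. This proves L\"uck approximation in positive characteristic for random permutation representations of free groups.
\end{abstract}

\section{Introduction}

Let $G$ be a finite connected graph with oriented edges $g_1,\ldots,g_k$, where $k\ge1$ and loops and multiple edges are allowed. A tuple $\s=(\s_1,\ldots,\s_k)\in S_n^{\;k}$ determines an \emph{$n$-lift} of $G$ on the vertex set $V(G)\times[n]$: if $g_j$ runs from $z$ to $z'$, we join $(z,i)$ to $(z',\s_j(i))$ for every $i\in[n]$. Throughout the paper $\s$ is uniformly random, and ``almost every'' means with probability tending to $1$ as $n\to\infty$. The adjacency matrix of the lift preserves the space of functions that sum to zero on every fiber. Its eigenvalues on this space are the \emph{new} eigenvalues.

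Friedman \cite{Fri03} conjectured that the new eigenvalues of almost every lift are bounded by $\rho+o_n(1)$, where $\rho$ is the spectral radius of the universal cover of $G$. Linial and Puder \cite{LP10} approached this through word maps. They conjectured that an invariant $\phi(w)$, read off the expected number of fixed points of the permutation $w(\s)$, equals a combinatorial invariant $\beta(w)$. They verified this for the values $0$ and $1$, and Lui and Puder \cite{LuP09} did so for the value $2$. The conjecture was proved in full in \cite{Pud14,PP15}, and Friedman's conjecture was proved by Bordenave and Collins \cite{BC19}. More recently, Huang and Xu \cite{HX26} established a local law for random lifts.

Estimates of this kind do not tell us whether a given number $\lambda$ in the bulk of the spectrum \emph{is} a new eigenvalue. Even for random $d$-regular graphs and $\lambda=0$ this was a well-known problem. Huang \cite{Hua21} and M\'esz\'aros \cite{Mes20} (see also \cite{NW18}) proved that for fixed $d\geq3$ the adjacency matrix is almost always invertible. For other base graphs the answer can change. If $G$ is bipartite with sides of different sizes, then $0$ is a new eigenvalue of every nontrivial lift. If $G$ is a single loop, the eigenvalues are dictated by the cycles of one permutation.

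We treat this question in the generality in which \cite{BC19} treats norms. Let $\F$ be the free group on $X=\{g_1,\ldots,g_k\}$, and let $\Sigma=X\cup X^{-1}$. We compose permutations from left to right and write $i\cdot w$ for the image of $i$ under $w(\s)$. Let $K$ be a field and let $A=\sum_w A_w w$ be an $a\times b$ matrix over the group algebra $K[\F]$. Its evaluation at $\s$ acts on functions $f:[n]\to K^b$ by
\[
(A(\s)f)(i)=\sum_w A_w\, f(i\cdot w).
\]
If $A$ is square and $K=\C$, we call $A(\s)$ \emph{new-singular} if it annihilates some $f\neq0$ with $\sum_i f(i)=0$. The event that $\lambda$ is a new eigenvalue of the lift is of this form. Our main result is

\begin{theorem}\label{thm:main}
Let $A$ be a square matrix over $\C[\F]$. At least one of the following holds.
\begin{enumerate}
\item[(0)] $A(\s)$ is new-singular for every $n\ge2$ and every $\s$.
\item[(1)] There are a word $u\neq1$ which is not a proper power and an integer $\ell\ge1$ with the following property: $A(\s)$ is new-singular whenever $u(\s)$ has a cycle whose length is divisible by $\ell$ and smaller than $n$. In this case almost every $A(\s)$ is new-singular.
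\item[(2)] There is a finite, possibly empty, list of linear equations modulo $2$ in the parities of $\s_1,\ldots,\s_k$ and of $n-1$ with the following property. If one of the equations fails, then $A(\s)$ is new-singular. The probability that all of them hold and $A(\s)$ is new-singular tends to $0$.
\end{enumerate}
\end{theorem}

In particular, the probability that $A(\s)$ is new-singular converges along the even integers and along the odd integers, and each limit is either $1$ or $1-2^{-j}$ for some $j\geq 0$. Parity enters, for example, because skew-symmetric matrices of odd order are singular. For graphs it plays no role:

\begin{theorem}\label{thm:lifts}
For every $G$ and every $\lambda\in\R$, the probability that $\lambda$ is a new eigenvalue of a random $n$-lift of $G$ tends to $0$ or to $1$. It tends to $1$ only for one of the reasons (0) and (1) of Theorem \ref{thm:main}. If $G$ is $d$-regular with $d\ge3$, it tends to $0$ for every $\lambda$.
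\end{theorem}

So a fixed number is a new eigenvalue with non-negligible probability only when this is forced in every lift, or forced by the cycles of one word. This parallels the values $0$ and $1$ of $\phi$ and $\beta$. Only finitely many algebraic integers of bounded degree have all their conjugates in $[-d,d]$. Hence, for regular $G$ with $d\geq 3$, the smallest degree over $\mathbb{Q}$ of a new eigenvalue tends to infinity in probability.

The first step of the proof is valid over all fields. The \emph{inner rank} $\rk A$ is the least $r$ for which $A$ is the product of an $a\times r$ matrix and an $r\times b$ matrix over $K[\F]$. Clearly $\rank\, A(\s)\le n\cdot\rk A$.

\begin{theorem}\label{thm:rank}
For every field $K$ and every matrix $A$ over $K[\F]$ there is a constant $C$ such that for all $n\geq1$ and $t\ge0$,
\[
\P\big(\rank\, A(\s)\le n\cdot\rk A-t\big)\le (n+1)^C\,2^{-t}.
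\]
\end{theorem}

The resulting error $O(\log n)$ is optimal, as $A=g_1-1$ shows. In characteristic $0$, the convergence of $\frac1n\rank\, A(\s)$ to $\rk A$ follows from L\"uck approximation \cite{Luc94,Jai19} and Linnell's theorem \cite{Lin93}. In positive characteristic, L\"uck approximation is to our knowledge open even for free groups, and Theorem \ref{thm:rank} establishes it for random permutations. For the ranks of other sparse random matrices see \cite{CEGHR23}. For the role of free group algebras in word measures see \cite{EPS24,ST26}.

We make no claim about deterministic sequences of permutations in positive characteristic, and we obtain no rate of convergence in Theorems \ref{thm:main} and \ref{thm:lifts}.

As in \cite{Hua21,Mes20}, we reduce modulo a large prime and compute the expected number of kernel vectors according to their empirical distribution. Those papers maximize the resulting entropy functional by arguments specific to regular graphs. For a general matrix three new ingredients are needed. We bound the functional by Friedman's maximum excess \cite{Fri15}. We show that its maximizers are preserved by all local maps, linear or not, which lets us classify them. Finally, we show that the constant in the asymptotics counts ``conservation laws'', and that these have degree at most two.

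Section \ref{sec:review} sets up the linear algebra. Section \ref{sec:proof} proves Theorem \ref{thm:main}, and Theorem \ref{thm:rank} is obtained on the way in Section \ref{sbs:entropy}. Section \ref{sec:lifts} proves Theorem \ref{thm:lifts}.

\section{Review of Systems and of Their Solutions}\label{sec:review}

This section recalls the notions we need from \cite{Fri15}, where systems are called sheaves, and adds some terminology. The letter $x$ always ranges over $X$ and the letter $y$ over $\Sigma$. We put $\epsilon(y)=1$ for $y\in X$ and $\epsilon(y)=-1$ otherwise.

\subsection{The Definition of the Maximum Excess}

\begin{definition}
A \textbf{system} $S$ over $K$ consists of finite-dimensional vector spaces $V$ and $E_y=E_{y^{-1}}$, together with linear maps $\pi_y:V\to E_y$, for $y\in\Sigma$. Its space of \textbf{solutions} is
\[
\Sol(S,\s)=\{v\in V^n~:~\pi_y v_i=\pi_{y^{-1}}v_{i\cdot y}\textrm{ for all }i,y\}.
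\]
The constant solutions form the space $V_0=\{v\in V:\pi_yv=\pi_{y^{-1}}v\textrm{ for all }y\}$. We write $c(S,\s)=\dim\Sol(S,\s)-\dim V_0$.
\end{definition}

Every $a\times b$ matrix $A$ gives a system $S_A$. Take a finite set $T$ of reduced words that contains $1$ and the support of $A$ and is closed under deleting the first letter. Let $V$ be the space of functions $\varphi:T\to K^b$. For every reduced word $yw\in T$, give $E_y$ a summand $K^b$, with components $\pi_y\varphi=\varphi(yw)$ and $\pi_{y^{-1}}\varphi=\varphi(w)$. Give $E_{g_1}$ one more summand $K^a$, with components $\pi_{g_1}\varphi=\sum_wA_w\varphi(w)$ and $\pi_{g_1^{-1}}\varphi=0$. The formula $\varphi_i(w)=f(i\cdot w)$ identifies $\ker A(\s)$ with $\Sol(S_A,\s)$. For square $A$ over $\C$, it follows that $A(\s)$ is new-singular iff $c(S_A,\s)>0$.

A \emph{subsystem} consists of subspaces $W\subseteq V$ and $D_y=D_{y^{-1}}\subseteq E_y$ with $\pi_yW\subseteq D_y$. Morphisms, quotients and direct sums are defined in the evident way.

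\begin{definition}
The \textbf{excess} of $S$ is $\exc(S)=\dim V-\sum_x\dim E_x$. The \textbf{maximum excess} $m(S)\geq0$ is the largest excess of a subsystem of $S$.
\end{definition}

For example, $\exc(S_A)=b-a$. The excess is additive in short exact sequences, and this has three consequences. First, the subsystems of excess $m(S)$ are closed under sums and intersections. Second, $m(S\oplus S')=m(S)+m(S')$. Third, $m(S)$ does not change under algebraic field extensions: a subsystem defined over an extension of degree $j$ is a subsystem of $S^{\oplus j}$ over $K$, with $j$ times the excess.

The next lemma is Friedman's theorem that the maximum excess scales under coverings.

\begin{lemma}\label{lem:cover}
Let $W_1,\ldots,W_n\subseteq V$ be subspaces with $\pi_xW_i=\pi_{x^{-1}}W_{i\cdot x}$ for all $i,x$. Then $\sum_i\big(\dim W_i-\sum_x\dim\pi_xW_i\big)\le n\cdot m(S)$.
\end{lemma}
\begin{proof}
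Let $\Gamma\le S_n$ be the group generated by $\s_1,\ldots,\s_k$. Consider the families of subspaces $(W'_\gamma,D_{x,\gamma})_{\gamma\in\Gamma}$ with $\pi_xW'_\gamma+\pi_{x^{-1}}W'_{\gamma x(\s)}\subseteq D_{x,\gamma}$. Define the excess of a family to be $\sum\dim W'_\gamma-\sum\dim D_{x,\gamma}$. The sum of all families of largest excess again has largest excess. It is invariant under left translations, so it does not depend on $\gamma$. Hence every family has excess at most $|\Gamma|\,m(S)$. Apply this to $W'_\gamma=W_{i\cdot\gamma}$ and $D_{x,\gamma}=\pi_xW_{i\cdot\gamma}$, and sum over $i$.
\end{proof}

\subsection{Simple Systems}\label{sbs:simple}

A system $S\ne0$ is \emph{simple} if $\exc(S)=0$ and every subsystem other than $0$ and $S$ has negative excess. It is \emph{absolutely simple} if it stays simple over the algebraic closure $\bar K$. If $\exc(S)=m(S)=0$, then the successive quotients in a maximal chain of subsystems of excess $0$ are simple. We call them the \emph{factors} of $S$. They correspond to the atomic factors in Cohn's theory \cite{Coh06}.

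A nonzero morphism between simple systems is an isomorphism. Indeed, its kernel and its image have non-positive excesses, and these add up to $0$. It follows that the endomorphisms of an absolutely simple system are scalars.

We call $S$ \emph{degenerate} if $\dim V=\sum_x\dim E_x=1$ and exactly one $\pi_y$ is nonzero. Such a system has no nonzero solutions.

\begin{lemma}\label{lem:basic}
If $S$ is simple and not degenerate, then every $\pi_y$ is onto, and every $0\ne v\in V$ has $\pi_yv\ne0$ for at least two letters $y$.
\end{lemma}
\begin{proof}
Suppose a functional $\eta\neq0$ on $E_y$ satisfies $\eta\pi_y=0$. Replacing $V$ by $\ker(\eta\pi_{y^{-1}})$ and $E_y$ by $\ker\eta$ gives a proper subsystem of non-negative excess. It must be $0$, so $S$ is degenerate. Similarly, a vector with at most one nonzero image generates a nonzero subsystem of non-negative excess. It must be $S$, so again $S$ is degenerate.
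\end{proof}

We call $v\in V$ \emph{thin} if $\pi_yv\neq0$ for exactly two letters $y$.

Let $w=y_1\cdots y_r\neq1$ be cyclically reduced and let $\mu\in K^*$. We define a system $C(w,\mu)$. The space $V$ has basis $s_0,\ldots,s_{r-1}$, and $E_x$ has basis $\{e_j:y_j=x^{\pm1}\}$. The only nonzero images of basis vectors are
\[
\pi_{y_j}s_{j-1}=e_j\quad(1\le j\le r),\qquad \pi_{y_j^{-1}}s_j=e_j\quad(1\le j<r),\qquad \pi_{y_r^{-1}}s_0=\mu e_r .
\]
The solutions of $C(w,\mu)$ correspond to the functions $f:[n]\to K$ with $f(i)=\mu f(i\cdot w)$. We call $S$ \emph{cyclic} if over $\bar K$ it is isomorphic to some $C(u,\mu)$ with $u$ not a proper power.

\begin{lemma}\label{lem:cyclic}
Cyclic systems are absolutely simple. Conversely, let $S$ be absolutely simple. If there is a nonzero morphism, in either direction, between $S$ and some $C(w,\mu)$, then $S$ is cyclic.
\end{lemma}
\begin{proof}
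Let $u$ be a non-power, and view the $s_j$ and $e_j$ as the vertices and edges of a cycle that spells $u$. Louder and Wilton \cite{LW17} proved that the immersion of this cycle in the bouquet of $k$ circles lifts to an embedding in the product of the bouquet with $\R$. Ordering by height, we obtain total orders on the bases of $V$ and of each $E_x$. Every $\pi_y$ is then strictly increasing, up to scalars, on the basis vectors that it does not kill.

Given a subsystem $(W,D)$, let $I$ be the set of leading basis vectors of the elements of $W$, so that $|I|=\dim W$. Every edge incident with $I$ is the leading basis vector of an element of some $D_x$. A nonempty proper set $I$ of vertices of a cycle is incident with more than $|I|$ edges. Hence $C(u,\mu)$ is simple over every field.

Now let $w=u^j$ with $u$ a non-power. The system $C(w,\mu)$ is obtained from $C(u,\cdot)$ by tensoring all spaces with $K^j$ and replacing the scalar by an invertible $j\times j$ matrix. Triangularizing this matrix over $\bar K$ gives a filtration whose quotients have the form $C(u,\mu')$. So there is a nonzero morphism between $S$ and one of these quotients, and it is an isomorphism.
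\end{proof}

\begin{definition}
A system is \textbf{wild} if it is absolutely simple and is neither degenerate nor cyclic.
\end{definition}

\begin{definition}
A \textbf{$j$-linear law} of $S$ is a family of $j$-linear forms $\Psi_y=\Psi_{y^{-1}}$ on the spaces $E_y$ such that
\[
\sum_y\epsilon(y)\,\Psi_y(\pi_yv_1,\ldots,\pi_yv_j)=0\qquad\textrm{for all }v_1,\ldots,v_j\in V.
\]
\end{definition}

Suppose that $\exc(S)=0$ and that $v\mapsto(\pi_yv)_y$ is injective, as is the case when $S$ is simple. The \emph{dual} system $S^\vee$ has the spaces $E_y^*$ and
\[
V^\vee=\Big\{(\alpha_y)\in\bigoplus_yE_y^*~:~\sum_y\epsilon(y)\,\alpha_y\pi_y=0\Big\},
\]
with the coordinate projections as its maps. Thus $S^{\vee\vee}=S$.

For a family $D=(D_x)$ of subspaces $D_x\subseteq E_x$, put $V(D)=\{v:\pi_yv\in D_y\textrm{ for all }y\}$. We also write $D$ for the subsystem $(V(D),D)$. Every subsystem of excess $m(S)$ has this form. The space $V^\vee(D^\perp)$ is the annihilator of $V+\bigoplus_yD_y$ in $\bigoplus_yE_y^*$, and counting dimensions gives
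\begin{equation}\label{eq:dual}
\exc_{S^\vee}(D^\perp)=\exc_S(D).
\end{equation}
So the dual of a simple system is simple. The dual of a degenerate or cyclic system is visibly of the same kind. Therefore \emph{the dual of a wild system is wild}.

A bilinear law is the same thing as a morphism $S\to S^\vee$. So if $S$ is absolutely simple, its bilinear laws form a space of dimension at most $1$, and a nonzero law is nondegenerate on every $E_y$. In characteristic other than $2$ such a law is symmetric or alternating, and we call $S$ \emph{orthogonal} or \emph{symplectic} accordingly.

We pass to finite fields by the following standard argument.

\begin{lemma}\label{lem:specialize}
Let $S$ be a system over $K$. There is a system $S'$ over a finite field with $m(S')=m(S)$ and $\dim\Sol(S',\s)\ge\dim\Sol(S,\s)$ for all $n$ and $\s$. If $K=\C$ and $S$ is wild, the finite field can be taken to be $\Fp$ for arbitrarily large primes $p$. Moreover, we can then arrange that $S'$ is wild, has the same $\dim V_0$, and is orthogonal iff $S$ is.
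\end{lemma}
\begin{proof}
Choose bases, and let $R\subseteq K$ be the ring generated by the entries of the maps $\pi_y$. The values of $m$ and of $\dim V_0$, and the properties of being wild and of being orthogonal, are first-order conditions on these entries over algebraically closed fields. Here we use that a cyclic system has $|u|=\dim V$, so that only finitely many words are relevant. These conditions therefore persist on a nonempty open subset of $\mathrm{Spec}\,R$.

Let $S'$ be the reduction of $S$ at a closed point of this subset. The residue field is finite, and ranks can only drop. In characteristic $0$, the subset has a point over a number field by the Nullstellensatz. A number field has infinitely many primes of degree one, which gives points over $\Fp$ for infinitely many $p$.
\end{proof}

\subsection{A Formula for the Expected Number of Solutions}

Let $K=\Fq$. The \emph{type} of $v\in V^n$ is the empirical distribution $\nu$ of $v_1,\ldots,v_n$. We call a distribution $\nu$ on $V$ \emph{balanced} if the push-forwards $\pi_x\nu$ and $\pi_{x^{-1}}\nu$ agree for all $x$. The type of a solution is balanced. The balanced distributions form a rational polytope, so the rational ones are dense among them.

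Let $N_\nu$ be the number of solutions of type $\nu$, and write $M(\cdot)$ for the multinomial coefficient. There are $M(n\nu)$ vectors of type $\nu$. If $\nu$ is balanced, each of them satisfies the equations of the letter $x$ with probability $1/M(n\pi_x\nu)$. Hence
\begin{equation}\label{eq:formula}
\E N_\nu=\frac{M(n\nu)}{\prod_xM(n\pi_x\nu)}=n^{O(1)}e^{nB(\nu)},\qquad\textrm{where}\quad B(\nu)=H(\nu)-\sum_xH(\pi_x\nu).
\end{equation}
Here $H$ is the Shannon entropy. The factor $n^{O(1)}$ lies between $(n+1)^{-C}$ and $(n+1)^{C}$, with $C$ depending only on $S$. The number of types is also at most $(n+1)^C$. The functional $B$ is the one that underlies Bowen's $f$-invariant \cite{Bow10}.

\section{Proof of the Main Theorem}\label{sec:proof}

We first reduce Theorem \ref{thm:main} to the following lemma. Put $\theta(S)=1$ if $S$ is orthogonal, and $\theta(S)=0$ otherwise.

\begin{lemma}\label{lem:key}
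Let $p$ be an odd prime and let $S$ be a wild system over $\Fp$. Then
\[
\limsup_{n\to\infty}\P\big(c(S,\s)>\theta(S)\big)\le\frac1{p-1}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Lemma \ref{lem:key}]
For a system over $\C$, the number $c(\cdot,\s)$ is the dimension of the space of solutions with $\sum_iv_i=0$. If $m(S_A)>0$, counting equations and unknowns in a subsystem gives $c(S_A,\s)\ge n-1$, which is case (0).

Otherwise $\exc(S_A)=m(S_A)=0$. The equations on vectors of sum zero then form a block triangular matrix, with one square block for each factor $S$ of $S_A$. So $A(\s)$ is new-singular iff $c(S,\s)>0$ for some factor $S$. We go through the possible factors.

A degenerate factor has no nonzero solutions, and neither does $C(u,\mu)$ when $\mu$ is not a root of unity. If $\mu$ has order $\ell$, the solutions of $C(u,\mu)$ have one dimension for each cycle of $u(\s)$ of length divisible by $\ell$. If such a cycle is shorter than $n$, it supports a nonconstant solution. For a non-power $u$, the numbers of cycles of $u(\s)$ of lengths $1,2,\ldots$ converge to independent Poisson variables with means $1,\frac12,\ldots$ (see \cite{Nic94,LP10}, and \cite{HP23} for the joint statement). Since $\sum_j\frac1{j\ell}=\infty$, such a cycle almost always exists. This is case (1).

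For a wild factor $S$, combine Lemmas \ref{lem:specialize} and \ref{lem:key} and let $p\to\infty$. We find that $c(S,\s)\le\theta(S)$ for almost every $\s$. It remains to determine the parity of $c(S,\s)$ when $S$ is orthogonal, with law $\Psi$.

Give $\bigoplus_yE_y^{\,n}$ the nondegenerate symmetric form induced by the forms $\epsilon(y)\Psi_y$. Both $V^n$ and the diagonal $\Delta=\{(a_y):a_y=a_{y^{-1}}\}$ are isotropic of half dimension. We have $\Sol(S,\s)=V^n\cap\tau\Delta$, where the isometry $\tau$ permutes the $n$ coordinates of $E_{x^{-1}}^{\,n}$ by $x(\s)$ for each $x$. It is classical that $\dim(V^n\cap\tau\Delta)$ and $\dim(V^n\cap\Delta)=n\dim V_0$ have the same parity iff $\det\tau=1$ (see \cite{Che54}). Hence
\[
c(S,\s)\equiv(n-1)\dim V_0+\sum_{j\,:\,\s_j\textrm{ odd}}\dim E_{g_j}\pmod 2 .
\]
If neither (0) nor (1) has occurred, the equations stating that these expressions vanish, one for each wild orthogonal factor, give case (2).
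\end{proof}

The rest of this section proves Lemma \ref{lem:key}. We bound $B$ in Section \ref{sbs:entropy}, find its maximizers in Section \ref{sbs:equality}, and count the solutions near each maximizer in Section \ref{sbs:count}.

\subsection{The Entropy Inequality}\label{sbs:entropy}

\begin{lemma}\label{lem:entropy}
Let $S$ be any system over $\Fq$. Then $B(\nu)\le m(S)\log q$ for every balanced $\nu$. Consequently, $\E|\Sol(S,\s)|\le(n+1)^Cq^{m(S)n}$ for some constant $C$.
\end{lemma}

The idea is that if there are too many solutions, then there are far too many $s$-tuples of solutions. The proof begins with a version of the pinning lemma of \cite{ACGM20,CEGHR23}.

\begin{proof}
Write $m=m(S)$. For a subspace $U\subseteq V^n$, let $U_i$ be its projection to the $i$-th coordinate. Call a pair $(i,j)\in[n]^2$ \emph{dependent} if the projection of $U$ to these two coordinates is smaller than $U_i\times U_j$. Suppose that more than $\varepsilon n^2$ pairs are dependent. Then some $i$ forms a dependent pair with more than $\varepsilon n$ indices $j$, and passing to $\{v\in U:v_i=0\}$ shrinks $U_j$ for each of them. This can happen at most $\dim V/\varepsilon$ times. So $\Sol(S,\s)$ always has a subspace $U$ of codimension at most $J=(\dim V)^2/\varepsilon$ with at most $\varepsilon n^2$ dependent pairs.

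Fix an integer $s$, and choose $s$ independent uniform elements of $U$. Together they form a solution of $S^{\oplus s}$. Its type $\nu$ has mean $\bar\nu=\frac1n\sum_i\mathrm{Unif}(U_i^{\,s})$, and each value $\nu(v)$ has variance at most $\varepsilon$. The functional $B$ of $S^{\oplus s}$ is uniformly continuous. So if $\varepsilon$ is small enough in terms of $S$ and $s$, then $B(\nu)\le B(\bar\nu)+1$ with probability at least $\frac12$.

Let $Q_0$ be the number of subspaces of $V$. Since $\bar\nu$ is a mixture of at most $Q_0$ uniform distributions, and since entropy is concave,
\[
H(\bar\nu)\le\log Q_0+\frac{s\log q}{n}\sum_i\dim U_i,\qquad H(\pi_x\bar\nu)\ge\frac{s\log q}{n}\sum_i\dim\pi_xU_i .
\]
The spaces $U_i$ satisfy the hypothesis of Lemma \ref{lem:cover}. Hence $B(\bar\nu)\le\log Q_0+sm\log q$.

Now fix $\delta>0$, and suppose that $\dim\Sol(S,\s)\ge(m+\delta)n$. We have shown that $S^{\oplus s}$ then has at least $\frac12q^{s(m+\delta)n-sJ}$ solutions whose type satisfies $B\le 1+\log Q_0+sm\log q$. By \eqref{eq:formula} and Markov's inequality,
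\[
\P\big(\dim\Sol(S,\s)\ge(m+\delta)n\big)\le n^{O(1)}\exp\big(n(1+\log Q_0-s\delta\log q)\big).
\]
Since $Q_0$ does not depend on $s$, we can choose $s$ so that this is at most $|V|^{-n}$ for large $n$. Then $\E|\Sol(S,\s)|\le q^{(m+\delta)n}+1$.

Comparing with \eqref{eq:formula} gives $B(\nu)\le(m+\delta)\log q$ for every rational balanced $\nu$. The first claim follows by continuity, as $\delta$ is arbitrary. Summing \eqref{eq:formula} over the types gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
The algebra $K[\F]$ is a free ideal ring. It therefore embeds in a skew field $\mathcal{D}$ over which the rank of every matrix equals its inner rank \cite{Coh06}. Consider the vectors $v\in V\otimes\mathcal{D}$ with $(\pi_x\otimes1)v=(\pi_{x^{-1}}\otimes x)v$ for all $x$. For the system $S_A$, the formula $\varphi(w)=wf$ identifies them with the kernel of $A$ on $\mathcal{D}^b$. Counting equations and unknowns in a subsystem therefore gives $m(S_A)\le b-\rk A$. Hence
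\[
n\cdot\rk A-\rank\, A(\s)\le\dim\Sol(S_A,\s)-n\cdot m(S_A).
\]
The theorem follows from Lemma \ref{lem:specialize}, Lemma \ref{lem:entropy} and Markov's inequality.
\end{proof}

\subsection{The Cases of Equality}\label{sbs:equality}

If $m(S)=0$, we call a balanced distribution $\nu$ \emph{extremal} if $B(\nu)=0$. A product of extremal distributions is extremal for the direct sum. A \emph{local map} $\kappa:S\to S'$ consists of arbitrary maps of sets $V\to V'$ and $E_x\to E'_x$ that commute with all the $\pi_y$. It need not be linear.

\begin{lemma}\label{lem:push}
Let $S$ and $S'$ be systems over $\Fq$ with $m(S)=m(S')=0$. If $\kappa:S\to S'$ is a local map and $\nu$ is extremal, then $\kappa\nu$ is extremal.
\end{lemma}
\begin{proof}
Let $\nu'$ be rational and balanced, and let $n\nu'$ be integral. Lemma \ref{lem:entropy}, applied to $S\oplus S$, gives $\E N_{\nu'}^2\le n^{O(1)}$. So by Cauchy--Schwarz, a solution of type $\nu'$ exists with probability at least $n^{-O(1)}e^{2nB(\nu')}$. Its image is a solution of $S'$ of type $\kappa\nu'$. By \eqref{eq:formula}, $B(\kappa\nu')\ge2B(\nu')$. Letting $\nu'\to\nu$ gives $B(\kappa\nu)\geq0$, and Lemma \ref{lem:entropy} gives the reverse inequality.
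\end{proof}

From here to the end of Section \ref{sec:proof}, $S$ is a wild system over $\Fp$, with $p$ odd. Since the maps $\pi_y$ are onto and $\exc(S)=0$, the uniform distribution $\nu_*$ on $V$ is extremal.

To study $B$ near $\nu_*$ we introduce a graph $\U$. Its vertices are the nonzero functionals on $V$. For every $x$ and every nonzero $\eta\in E_x^*$, it has an $x$-edge from $\eta\pi_x$ to $\eta\pi_{x^{-1}}$. As with the graph of the same name in \cite{LP10,LuP09}, the essential point is the absence of cycles.

\begin{lemma}\label{lem:forest}
The graph $\U$ is a forest.
\end{lemma}
\begin{proof}
Suppose $\U$ has a cycle, with vertices $\xi_0,\ldots,\xi_r=\xi_0$ and edges $\eta_1,\ldots,\eta_r$. Then $\xi_{j-1}=\eta_j\pi_{y_j}$ and $\xi_j=\eta_j\pi_{y_j^{-1}}$ for suitable letters $y_j$. Since the $\pi_y$ are onto, a vertex and a letter determine at most one edge. So $w=y_1\cdots y_r$ is cyclically reduced. The maps $v\mapsto\sum_j\xi_j(v)s_j$ on $V$ and $a\mapsto\sum_{j:y_j=x^{\pm1}}\eta_j(a)e_j$ on $E_x$ form a nonzero morphism $S\to C(w,1)$. This contradicts Lemma \ref{lem:cyclic}.
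\end{proof}

Let $L$ be the lattice of integer-valued functions on $V$ with sum zero. Let $L'$ be the direct sum of the analogous lattices for the spaces $E_x$. Define
\[
\partial:L\to L',\qquad \partial f=(\pi_xf-\pi_{x^{-1}}f)_x ,
\]
where $\pi_yf$ is the push-forward. We give $L\otimes\R$ the norm $\|f\|^2=|V|\sum_vf(v)^2$, and we treat each summand of $L'\otimes\R$ likewise. By Parseval, $\|f\|^2=\sum_{\xi\ne0}|\hat f(\xi)|^2$, where $\hat f(\xi)=\sum_vf(v)\zeta^{\xi(v)}$ and $\zeta$ is a primitive $p$-th root of unity.

We have $\widehat{\pi_yf}(\eta)=\hat f(\eta\pi_y)$. So the Fourier transform turns $\partial$ into the coboundary map of $\U$, which is onto because $\U$ is a forest. In particular $\partial L$ has finite index in $L'$.

Let $P$ be the kernel of $\partial$ on $L\otimes\R$. Its elements are the $f$ for which $\hat f$ is constant on each component $T$ of $\U$. Expanding the entropies, for small $f\in P$ we get
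\begin{equation}\label{eq:hessian}
B(\nu_*+f)=-\tfrac12Q(f)+O(\|f\|^3),\qquad Q(f)=\|f\|^2-\sum_x\|\pi_xf\|^2=\sum_T|\hat f(T)|^2 .
\end{equation}
The last equality holds because each $T$ has one more vertex than it has edges. So $Q$ is positive definite on $P$, and $\nu_*$ is isolated among the extremal distributions.

\begin{lemma}\label{lem:extremal}
An extremal distribution of a wild system is either $\nu_*$ or the point mass at an element of $V_0$.
\end{lemma}
\begin{proof}
We add independent copies, in the spirit of the doubling argument of \cite{GN14}. Let $\nu$ be extremal. Lemma \ref{lem:push}, applied to the sum map $S^{\oplus j}\to S$, shows that every convolution power $\nu^{*j}$ is extremal. Let $W$ be the span of the differences of points in the support of $\nu$. As $j\to\infty$ through multiples of $p$, the powers $\nu^{*j}$ converge to $\mathrm{Unif}(W)$, which is therefore extremal. This says that $(W,(\pi_xW)_x)$ is a subsystem of excess $0$. Hence $W=0$ or $W=V$.

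If $W=0$, then $\nu$ is a balanced point mass. If $W=V$, then $\nu^{*j}=\nu_*$ for some $j$, because $\nu_*$ is isolated. So $\hat\nu(\xi)^j=0$ for all $\xi\neq0$, and $\nu=\nu_*$.
\end{proof}

\subsection{Counting the Solutions}\label{sbs:count}

By Lemma \ref{lem:extremal}, only the types near a constant solution and the types near $\nu_*$ can contribute.

\subsubsection{Solutions Close to a Constant}

\begin{lemma}\label{lem:sparse}
There is a $\delta>0$ such that for almost every $\s$, every nonconstant solution differs from every constant solution in more than $\delta n$ coordinates.
\end{lemma}
\begin{proof}
After subtracting the constant, we must show that no nonzero solution $v$ has support $I$ of size at most $\delta n$. Form a graph on $I$ with an $x$-edge from $i$ to $i\cdot x$ whenever $\pi_xv_i\ne0$. By Lemma \ref{lem:basic} all its degrees are at least $2$, and $i$ has degree $2$ iff $v_i$ is thin.

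Consider a non-backtracking walk through vertices of degree $2$. At each vertex $i$, record $v_i$ and the letter by which the walk leaves. There are at most $R=2|V|$ possible records. If a record repeats, the vectors met between its two occurrences are the images of $s_0,s_1,\ldots$ under a nonzero morphism $C(w,1)\to S$. This contradicts Lemma \ref{lem:cyclic}. So no component is a cycle, and every path of vertices of degree $2$ has at most $R$ vertices.

Suppose the graph has $|I|+h$ edges. Then it has at most $2h$ vertices of degree at least $3$, and they are joined by at most $3h$ such paths. Hence $h\ge\gamma|I|$, where $\gamma=1/(2+3R)$.

Given a set of $s$ points, there are at most $2^{ks}$ ways to choose at least $(1+\gamma)s$ pairs $(i,x)$ with $i$ in the set. For each choice, all the points $i\cdot x$ lie in the set with probability at most $(s/n)^{(1+\gamma)s}$. So the probability that $v$ exists is at most
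\[
\sum_{1\le s\le\delta n}\binom ns2^{ks}\Big(\frac sn\Big)^{(1+\gamma)s}\le\sum_{1\le s\le\delta n}\Big(e\,2^k\Big(\frac sn\Big)^{\gamma}\Big)^s .
\]
This tends to $0$ if $e\,2^k\delta^\gamma<\frac12$.
\end{proof}

\subsubsection{Solutions Close to Uniform}

\begin{lemma}\label{lem:laplace}
$\displaystyle\limsup_{\varepsilon\to0}\ \limsup_{n\to\infty}\sum_{\|\nu-\nu_*\|\le\varepsilon}\E N_\nu\le[L':\partial L]$.
\end{lemma}
\begin{proof}
In our normalization $\covol(L)=|V|^{|V|/2}$, and similarly for the summands of $L'$. Also $\dim P=\rank\, L-\rank\, L'$. Let $\nu$ be a balanced type with $\|\nu-\nu_*\|\le\varepsilon$, and put $f=n(\nu-\nu_*)\in P$. Stirling's formula, \eqref{eq:formula} and \eqref{eq:hessian} give
\[
\E N_\nu\le(1+O(\varepsilon)+o_n(1))\,\frac{\covol(L)}{\covol(L')}\,(2\pi n)^{-\dim P/2}\,e^{-(1-O(\varepsilon))Q(f)/2n}.
\]
The functions $f$ lie in a single coset of the lattice $L\cap P$. Comparing the sum with a Gaussian integral, we bound the double limit by
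\[
\frac{\covol(L)}{\covol(L')\,\covol(L\cap P)\,\sqrt{\det Q}}=\frac{[L':\partial L]}{\sqrt{\det(\partial\partial^*)\cdot\det Q}} .
\]
Here $\det Q$ is taken on $P$, and we have used the identity
\[
\covol(\partial L)=\sqrt{\det(\partial\partial^*)}\;\covol(L)/\covol(L\cap P).
\]
We compute both determinants on the Fourier side. The matrix-tree theorem gives $\det(\partial\partial^*)=\prod_T|T|$, where $|T|$ is the number of vertices of the component $T$. On $P$ we have $\|f\|^2=\sum_T|T|\,|\hat f(T)|^2$, so \eqref{eq:hessian} gives $\det Q=\prod_T|T|^{-1}$. The two determinants cancel.
\end{proof}

\subsubsection{Conservation Laws}

It remains to bound the index $[L':\partial L]$. The characters of $L'/\partial L$ are the families of functions $\psi_y=\psi_{y^{-1}}:E_y\to\R/\Z$ with $\psi_y(0)=0$ and
\begin{equation}\label{eq:conservation}
\sum_y\epsilon(y)\,\psi_y(\pi_yv)=0\qquad\textrm{for all }v\in V.
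\end{equation}
We call them \emph{conservation laws}. We will see that they are governed by the multilinear laws of Section \ref{sbs:simple}.

\begin{lemma}\label{lem:cubic}
A wild system over $\Fp$ has no nonzero $j$-linear law with $j\ge3$.
\end{lemma}
\begin{proof}
A $j$-linear law $\Psi$ defines a local map $\kappa:S^{\oplus(j-1)}\to S^\vee$. On the spaces $E_y^{\,j-1}$ it is given by $(a_1,\ldots,a_{j-1})\mapsto\Psi_y(a_1,\ldots,a_{j-1},\cdot\,)$, and on $V^{j-1}$ by
\[
\kappa(v_1,\ldots,v_{j-1})=\big(\Psi_y(\pi_yv_1,\ldots,\pi_yv_{j-1},\cdot\,)\big)_y\in V^\vee .
\]
Let $\nu$ be the image of the uniform distribution under $\kappa$. By Lemma \ref{lem:push}, $\nu$ is extremal for the wild system $S^\vee$.

Let $\xi$ be a functional on $V^\vee$. Averaging over $v_1$ first, we see that $\hat\nu(\xi)$ is the probability that $\xi\kappa(\,\cdot\,,v_2,\ldots,v_{j-1})$ vanishes identically. This probability is positive, since $j\geq3$ and $v_2$ may be $0$. So $\nu$ is not uniform, and by Lemma \ref{lem:extremal} it is a point mass. Hence $\kappa=0$. Since the $\pi_y$ are onto, $\Psi=0$.
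\end{proof}

\begin{lemma}\label{lem:index}
$[L':\partial L]\le|V_0|\,p^{\theta(S)}$.
\end{lemma}
\begin{proof}
The Fourier transform is invertible over $\Z[1/p,\zeta]$, and the coboundary map of a forest is onto over every ring. So $L'/\partial L$ is a $p$-group, and the values of a conservation law have $p$-power order.

The augmentation ideal of $(\Z/p^t)[E_y]$ is nilpotent for every $t$. So every conservation law has finite \emph{degree}: for some $j$, all $(j+1)$-fold differences of all the $\psi_y$ vanish. If the degree is at most $j$, the $j$-fold differences of $\psi_y$ are constants. They define a symmetric $j$-linear form $\Psi_y$ on $E_y$ with values in $\frac1p\Z/\Z\cong\Fp$. Taking $j$-fold differences in \eqref{eq:conservation} shows that $\Psi$ is a $j$-linear law, and it is zero only if the degree is at most $j-1$.

Only the zero law has degree $0$. Hence $[L':\partial L]$ is at most the product, over $j\geq1$, of the numbers of symmetric $j$-linear laws. The $1$-linear laws form the kernel of the transpose of the square map $(\pi_x-\pi_{x^{-1}})_x$, so there are $|V_0|$ of them. There are $p^{\theta(S)}$ symmetric bilinear laws. For $j\geq 3$ there is only the zero law, by Lemma \ref{lem:cubic}.
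\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Take $\delta$ from Lemma \ref{lem:sparse}. Let $Y$ be the number of solutions that differ from every constant solution in more than $\delta n$ coordinates. Consider the balanced $\nu$ with $\|\nu-\nu_*\|\ge\varepsilon$ and $\nu(v)\le1-\delta$ for all $v\in V_0$. They form a compact set, on which $B<0$ by Lemmas \ref{lem:entropy} and \ref{lem:extremal}. By \eqref{eq:formula}, these types contribute $o_n(1)$ to $\E Y$. So Lemmas \ref{lem:laplace} and \ref{lem:index} give $\limsup\E Y\le|V_0|\,p^{\theta}$, where $\theta=\theta(S)$.

If $c(S,\s)>\theta$ and the conclusion of Lemma \ref{lem:sparse} holds, then $Y\ge|V_0|(p^{\theta+1}-1)$. By Markov's inequality,
\[
\limsup_{n\to\infty}\P\big(c(S,\s)>\theta\big)\le\frac{p^\theta}{p^{\theta+1}-1}\le\frac1{p-1}.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Back to Random Lifts}\label{sec:lifts}

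Fix $G$ and $\lambda$, and identify the letters $y\in\Sigma$ with the directed edges of $G$. We encode the eigenvalue equation by a system $S$ over $\C$. For a vertex $z$ of $G$ put
\[
V_z=\Big\{\big(a,(b_y)_{y\textrm{ leaving }z}\big)~:~\sum_yb_y=\lambda a\Big\}.
\]
Let $V=\bigoplus_zV_z$ and $E_y=\C^2$. The map $\pi_y$ vanishes on $V_z$ unless $y$ leaves $z$. In that case it equals $(a,b_y)$ if $y\in X$ and $(b_y,a)$ otherwise. We think of $a$ as the value of a function at a point above $z$, and of the $b_y$ as its values at the neighbors. The solutions of $S$ are then the $\lambda$-eigenfunctions of the lift, and $c(S,\s)$ is the multiplicity of $\lambda$ as a new eigenvalue.

Since $\dim V_z=\deg z$, we have $\exc(S)=0$. The determinant form $\omega$ on $\C^2$ is an alternating law of $S$, because
\[
\sum_{y\textrm{ leaving }z}(ab_y'-b_ya')=a\lambda a'-\lambda aa'=0.
\]
It identifies $S$ with $S^\vee$. So by \eqref{eq:dual}, $\exc(D^\perp)=\exc(D)$, where $\perp$ now refers to $\omega$.

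Call $D$ \emph{isotropic} if $D\subseteq D^\perp$, that is, if every $D_y$ has dimension at most $1$. We have $V(D)=\bigoplus_zV_z(D)$, where $V_z(D)=V_z\cap V(D)$. For isotropic $D$, each nonzero $V_z(D)$ is of one of two kinds.
\begin{itemize}
\item[(a)] It contains a vector with $a\neq0$. Then $D_y\ne0$ for every $y$ leaving $z$, and $a$ determines all the $b_y$. So $\dim V_z(D)=1$.
\item[(b)] All its vectors have $a=0$. Let $\Sigma_z$ be the set of letters $y$ leaving $z$ for which $D_y$ is the axis of the coordinate $b_y$. Then $V_z(D)$ consists of all $(b_y)$ supported on $\Sigma_z$ with sum zero, and its dimension is $|\Sigma_z|-1$.
\end{itemize}

\begin{lemma}\label{lem:graphs}
Suppose $m(S)=0$, and let $D$ be maximal among the isotropic subsystems of excess $0$. Then $D^\perp/D$ is a direct sum of simple symplectic systems. Moreover, if the factors of $S$ are taken along a chain through $D$ and $D^\perp$, then none of them is both wild and orthogonal.
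\end{lemma}
\begin{proof}
Let $D'/D$ be a simple subsystem of $D^\perp/D$. By the maximality of $D$, the law that $\omega$ induces on $D'/D$ is nonzero, hence nondegenerate. So $D'/D$ is symplectic, and $D'^\perp/D$ is a complement to it. The first claim follows by induction.

Next let $N=D''/D'$ be a factor with $D'\subset D''\subseteq D$. Its spaces $E_y$ have dimension at most $1$. Its space $V$ is a direct sum of spaces $N_z\subseteq\C^{j_z}$, where $j_z$ is the number of letters $y$ leaving $z$ with $D''_y\ne D'_y$. Suppose $N$ is wild and orthogonal. Then each $N_z$ is isotropic for a nondegenerate form on $\C^{j_z}$. Since $\exc(N)=0$, this forces $\dim N_z=j_z/2$ for all $z$.

If $V_z(D'')$ is of kind (a), then $\dim N_z\le1$. If it is of kind (b), then all $j_z$ letters lie in $\Sigma_z$ by Lemma \ref{lem:basic}, so $\dim N_z\ge j_z-1$. In both cases $j_z\in\{0,2\}$. Thus every nonzero $N_z$ is spanned by a thin vector. Following these vectors along the edges of $G$, we close a cycle and obtain a nonzero morphism $C(w,\mu)\to N$. This contradicts Lemma \ref{lem:cyclic}.

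Finally, $\omega$ identifies $D'^\perp/D''^\perp$ with $N^\vee$. So the factors of $S/D^\perp$ are the duals of the factors of $D$, and none of them is both wild and orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifts}]
Apply the proof of Theorem \ref{thm:main} to $S$. By Lemma \ref{lem:graphs}, the list of equations in case (2) is empty. This proves the first two assertions.

Now let $G$ be $d$-regular with $d\ge3$. We must show that $m(S)=0$ and that no factor is cyclic. Let $D$ be any isotropic subsystem. Let $Z_a$ and $Z_b$ be the sets of vertices of kinds (a) and (b). An edge of $G$ contributes to at most one of the sets $\Sigma_z$, and at most once, because its two directions correspond to different axes. Let $t$ be the number of edges $x$ with $D_x\neq0$ that contribute to no $\Sigma_z$ with $z\in Z_b$. Then $\exc(D)=|Z_a|-|Z_b|-t$.

Each of the $d|Z_a|$ letters leaving $Z_a$ either ends in $Z_b$ or lies on one of these $t$ edges. So $d|Z_a|\le d|Z_b|+2t$, and
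\[
\exc(D)\le\Big(\frac2d-1\Big)t\le0 .
\]
If $\exc(D)=0$, then $t=0$, and every edge that meets $Z_a\cup Z_b$ joins $Z_a$ to $Z_b$. As $G$ is connected, either $D=0$ or every $D_x$ is a line.

The smallest subsystem $D$ of excess $m(S)$ is isotropic, since $D^\perp$ has the same excess. Hence $m(S)=0$. Now take $D$ as in Lemma \ref{lem:graphs}. If $D=0$, then $S$ is a direct sum of simple subsystems. Otherwise the previous paragraph shows that $D=D^\perp$ and that $D$ is simple, so the factors of $S$ are $D$ and its dual. In both cases it is enough to show that no subsystem of $S$ is cyclic.

A cyclic subsystem is spanned by thin vectors. Since $d\ge3$, a thin vector has $a=0$ at every vertex. So $\pi_x$ and $\pi_{x^{-1}}$ map the subsystem into the two different axes of $\C^2$. But in a cyclic system these two maps have the same nonzero image for some $x$. This contradiction completes the proof.
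\end{proof}

\end{document}
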